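\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\G{\mathbb G}
\def\H{\mathbb H}
\def\K{\mathbb K}
\def\g{\mathfrak g}
\def\n{\mathfrak n}
\def\B{\mathcal B}
\def\D{\mathcal D}
\def\P{\mathcal P}
\def\MCP{{\rm MCP}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\osc}{osc}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Measure contraction in Carnot groups of arbitrary step}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a Carnot group satisfies a measure contraction property if and only if its squared distance is horizontally semiconcave, and if and only if its End-Point mapping is uniformly open along minimizing geodesics. All complex Carnot groups have these properties. We also give an algebraic obstruction, which is a complete criterion in step three when the third layer is a line, and a group of step four for which the answer depends on the metric.
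\end{abstract}

\section{Introduction}

The measure contraction property of Ohta \cite{ohta} and Sturm \cite{sturm} is a synthetic lower bound on the Ricci curvature which can hold in sub-Riemannian geometry. This paper characterizes the Carnot groups that satisfy it. Let $\G$ be a Carnot group of dimension $n$ and step $s$, with identity $0$ and Lie algebra $\g=V_1\oplus\cdots\oplus V_s$. A scalar product on $V_1$ defines a left-invariant sub-Riemannian distance $d$. We denote by $\vol$ a Haar measure.

\begin{definition}
The group $\G$ satisfies $\MCP(0,N)$ if, for every measurable set $A$ with $0<\vol(A)<\infty$, there is a probability measure on the minimizing geodesics $\gamma:[0,1]\to\G$ issued from $0$ such that the law of $\gamma(1)$ is $\vol|_A/\vol(A)$ and the law of $\gamma(t)$ is at most $t^{-N}\vol/\vol(A)$ for every $t\in(0,1]$.
\end{definition}

When the cut loci are negligible, this is the inequality $\vol(A_t)\geq t^N\vol(A)$ of \cite{rifford}, where $A_t$ is the $t$-interpolation of $A$ from $0$. The least admissible $N$ is called the curvature exponent.

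Juillet \cite{juillet} established the property for Heisenberg groups. Rifford \cite[Theorem 1]{rifford} extended it to ideal Carnot groups, those with no non-constant singular minimizing geodesic; such groups have step at most two \cite{rizzi}. The most general positive result so far is due to Badreddine and Rifford \cite{br}. It covers the groups whose distance is locally Lipschitz in charts off the diagonal, among them all groups of step two. In the other direction, Borza and Rizzi \cite{borza} showed that the property fails in the Engel group and, under a Sard hypothesis, in every group that has the Engel group as a quotient. They conjectured that it fails in the presence of a strong Goh--Legendre geodesic, and they left open whether its validity can depend on the scalar product.

Set $f:=d(0,\cdot)^2/2$, and let $\Delta=\sum X_i^2$ be the sub-Laplacian of an orthonormal basis of $V_1$. A control $u\in L^2([0,1];V_1)$ has a trajectory $\gamma$ issued from $0$, with end point $E(u)$. For $\theta>0$, let $\B_u(\theta)\subset\g$ be the convex hull of the vectors
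$$
\theta^k\bigl[\Ad_{\gamma(t_1)}Y_1,[\ldots,\Ad_{\gamma(t_k)}Y_k]\bigr],\qquad k\geq1,\quad t_i\in[0,1],\quad Y_i\in V_1,\quad |Y_i|\leq1 .
$$
The mapping $E$ always sends the ball of radius $\theta$ around $u$ into $\exp(C\B_u(\theta))E(u)$. Condition (iii) below asks for the reverse inclusion at minimizers.

\begin{theorem}\label{THM1}
For every Carnot group, the following are equivalent:
\begin{itemize}
\item[(i)] $\G$ satisfies $\MCP(0,N)$ for some $N$;
\item[(ii)] there is $C$ such that $f(x\exp Y)+f(x\exp(-Y))-2f(x)\leq C|Y|^2$ for all $x\in\G$ and $Y\in V_1$;
\item[(iii)] there is $C$ such that, for every minimizing control $u$, every $\theta>0$ and every $\xi\in\B_u(\theta)$, some $w$ with $\|w\|_{L^2}\leq C\theta$ satisfies $E(u+w)=\exp(\xi)E(u)$.
\end{itemize}
When they hold, all minimizing geodesics are normal, the cut loci are negligible, and the curvature exponent is the least $N$ such that $\Delta f\leq N$ in the sense of distributions.
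\end{theorem}

No Sard property is assumed. In an ideal group, $E$ is a submersion at every non-zero minimizer, so (iii) follows from compactness and homogeneity, and we recover Rifford's theorem. Horizontal semiconcavity, in a weaker form, is the tool of \cite{br}. Property (ii) itself was proved in step two by Dragoni, Liu and Zhang \cite{dlz}, and disproved in the Engel group by Montanari and Morbidelli \cite{mm}.

The proof yields a criterion that can be checked without computing geodesics, and the next three results rest on it. Call $\G$ \emph{complex} if $\g$ is a complex Lie algebra and the layers are complex subspaces. The complexification of any Carnot group is an example.

\begin{theorem}\label{THM2}
Every complex Carnot group, with any real scalar product on its first layer, satisfies $\MCP(0,N)$ for some $N$.
\end{theorem}

This gives non-Lipschitz examples in every step $s\geq4$ (see Section \ref{SECcomments}). Consider now the following cone of bilinear forms on $V_1$:
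$$
\mathcal C:=\bigl\{b_{\mu,X}\ \big|\ \mu\in V_3^*,\ X\in V_1\bigr\},\qquad b_{\mu,X}(Y,Y'):=\mu\bigl([Y,[X,Y']]\bigr).
$$

\begin{theorem}\label{THM3}
If $\G$ satisfies $\MCP(0,N)$ for some $N$, then $\mathcal C$ contains no non-zero symmetric semidefinite form. Conversely, if $s\leq3$ and the closure of $\mathcal C$ contains no such form, then $\G$ satisfies $\MCP(0,N)$ for some $N$.
\end{theorem}

The first assertion holds in every step and settles the conjecture of Borza and Rizzi for Carnot groups. If $s=3$ and $\dim V_3=1$, then $\mathcal C$ is a vector space, so the criterion is necessary and sufficient. One would like such a condition on the Lie algebra in general, but none exists.

\begin{theorem}\label{THM4}
There is a stratified group of step four with two scalar products on its first layer, such that $\MCP(0,N)$ holds for some $N$ with one of them and for no $N$ with the other.
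\end{theorem}

The proof of Theorem \ref{THM1} compares a minimizer with better and better normal geodesics, magnifying the difference each time. The limits are minimizers of polynomial control systems, and the bound $\Delta f\leq N$ forces them to be normal. That step borrows the Busemann functions of Cheeger and Gromoll \cite{cg}, the heat comparison of Cheeger and Yau \cite{cy}, and the parabolic approximation of Colding and Naber \cite{cn}. Our tangent systems are nilpotent approximations in the sense of control theory \cite{sussmann}, and (iii) is a uniform relative of the pliability of Juillet and Sigalotti \cite{js}.

Section \ref{SECprelim} sets up these tools, Section \ref{SECproof} proves the four theorems, and Section \ref{SECcomments} gives examples and open problems.

\section{Preliminaries}\label{SECprelim}

The letters $J,J'$ denote compact intervals with non-empty interior, and $\|\cdot\|_J$ is the norm of $L^2(J)$. We identify $V_1$ with its dual. We pass to subsequences without changing notation.

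\subsection{Control systems on nilpotent groups}

A \emph{system} $(\K,a)$ consists of a simply connected nilpotent Lie group $\K$, with Lie algebra $\mathfrak k$, and a continuous family of linear maps $a(t):V_1\to\mathfrak k$. The trajectories of a control $w$ solve $\dot g=g\cdot a(t)w(t)$. The group $\G$ is the system in which $a$ is the inclusion. In exponential coordinates, with universal constants $c_k$,
\begin{equation}\label{bch}
\frac{d}{dt}\log g=aw+\frac12[\log g,aw]+\sum_{k\geq2}c_k\ad_{\log g}^k(aw).
\end{equation}
Thus $\log g$ is a finite sum of iterated integrals. If the brackets and the maps $a$ converge uniformly, then the End-Point mappings converge in $C^1$ on bounded sets, and weakly convergent controls have uniformly convergent trajectories.

If $c$ is a trajectory of a control $v$, set $a_c(t):=\Ad_{c(t)}a(t)$. Then $gc$ is a trajectory of $v+w$ in $(\K,a)$ exactly when $g$ is a trajectory of $w$ in $(\K,a_c)$. Up to a right translation, the differential of the End-Point mapping at $v$ is therefore $w\mapsto\int a_cw$. The control $v$ is \emph{nonsingular} if this map is onto. It is \emph{normal} if $v=p\circ a_c$ for some $p\in\mathfrak k^*$. It is a \emph{minimizer} if it has least $L^2$ norm among the controls with the same end points, and a \emph{loop} if it steers $0$ to $0$.

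Let $\B(a,J,\theta)$ be the convex hull of the vectors $\theta^k[a(t_1)Y_1,[\ldots,a(t_k)Y_k]]$ with $k\geq1$, $t_i\in J$ and $|Y_i|\leq1$. Define $\B_2(a,J,\theta)$ in the same way with $k\geq2$. The Jacobi identity gives $[\B,\B]\subset C\B_2$. Suppose that $\|w\|_{L^1(J)}\leq C_0\theta$ and that $\log g\in C_0\B$ at one time of $J$. Iterating (\ref{bch}), we get on $J$, for $|Y|\leq1$,
\begin{equation}\label{box}
\log g\in C\B,\qquad \frac{d}{dt}\log g-aw\in\frac{C|w|}{\theta}\B_2,\qquad (a_g-a)Y\in\frac C\theta\B_2,
\end{equation}
where $C$ depends only on $C_0$ and the step. In particular $\B_2(a_g,J,\theta)\subset C\B_2(a,J,\theta)$.

We call a system \emph{steady} if the span of the images of $a(t)$, $t\in J$, does not depend on the subinterval $J$ and generates $\mathfrak k$.

\begin{lemma}\label{LEMsteady}
A steady system has a nonsingular control on every interval.
\end{lemma}

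\begin{proof}
Among the trajectories $c$ defined on a proper initial segment $[t_0,t_1]$ of the interval, choose one for which the span $\Sigma$ of the images of $a_c$ has maximal dimension. Prolonging $c$ does not enlarge $\Sigma$. Concentrating controls near times $t_1<\tau_1<\cdots<\tau_k<\tau$ shows that $\Ad_{c(t_1)}\Ad_ga(\tau)Y\in\Sigma$ for $g=\prod_i\exp(r_ia(\tau_i)Y_i)$. Differentiating in the $r_i$ gives $[a(\tau_1)Y_1,[\ldots,a(\tau)Y]]\in\Ad_{c(t_1)}^{-1}\Sigma$. By steadiness these brackets span $\mathfrak k$.
\end{proof}

\subsection{The sub-Laplacian of the squared distance}

We write $\nabla$ for the horizontal gradient. Inequalities on $\Delta f$ are meant in the sense of distributions.

\begin{lemma}\label{LEMlap}
We have $|\nabla f|^2=2f$ almost everywhere, and $\MCP(0,N)$ implies $\Delta f\leq N$. Conversely, if $\Delta f\leq N$ and all minimizers are normal, then the cut loci are negligible and $\MCP(0,N)$ holds.
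\end{lemma}

\begin{proof}
The function $d_0=d(0,\cdot)$ is $1$-Lipschitz, hence Pansu differentiable at almost every $x$ \cite{pansu}, with $|\nabla d_0|\leq1$. Let $\gamma$ be a minimizing geodesic from $0$ to such a point. Since $d_0(\gamma(1-r))=(1-r)d_0(x)$, we must have $|\nabla d_0(x)|=1$ and $\gamma(1-r)=x\exp(-r\nabla f(x)+o(r))$. Let $\varphi\geq0$ be a test function, and apply $\MCP(0,N)$ to a ball $A$ containing its support. The mean of $\varphi(\gamma(t))$ is at most $t^{-N}\int\varphi/\vol(A)$, with equality at $t=1$. Differentiating at $t=1$ gives $-\int\langle\nabla\varphi,\nabla f\rangle\leq N\int\varphi$.

For the converse, a singular normal geodesic ends at a critical value of the sub-Riemannian exponential mapping. So the end points of singular minimizers form a null set. Under this condition, it is proved in \cite[Sections 2.1 and 2.2]{br} that the cut loci are negligible, that $f$ is smooth on an open set of full measure, and that $\MCP(0,N)$ is equivalent to $\Delta f\leq N$ on that set.
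\end{proof}

If $\Delta f\leq N$, the chain rule shows that for every $y\in\G$ the functions
\begin{equation}\label{subsuper}
(t-t_0)^{-N/2}\exp\Bigl(-\frac{d(y,x)^2}{2(t-t_0)}\Bigr),\qquad (t_1-t)^{-N/2}\exp\Bigl(\frac{d(y,x)^2}{2(t_1-t)}\Bigr)
\end{equation}
are respectively a subsolution (for $t>t_0$) and a supersolution (for $t<t_1$) of $\partial_t-\frac12\Delta$. Continuous sub- and supersolutions obey the weak maximum principle, because they can be smoothed by convolution in time and on the left.

\subsection{Tame and regular controls}

\begin{definition}
A function $\varphi$ on $[0,1]$ is $M$-tame if $\varphi=P\circ z$, where $P$ is a polynomial map of degree at most $M$, and $z:[0,1]\to[-M,M]^M$ solves $\dot z=Q(z)$ for a polynomial vector field $Q$ whose degree and coefficients are bounded by $M$. Functions on other intervals are first reparametrized affinely.
\end{definition}

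The coefficients of $P$ are not restricted. The next lemma is a form of the Noetherian argument for Bernstein inequalities (see \cite{fy}); a finite-order estimate plays a similar role in \cite{br}. Its constants depend only on $M$ and, for $C_k$, on $k$.

\begin{lemma}\label{LEMtame}
\begin{itemize}
\item[(i)] Restrictions of $M$-tame functions are $M$-tame. Their sums, products and primitives are $M'$-tame.
\item[(ii)] There is $\ell$ such that, if $\varphi$ is $M$-tame on $J\supset J'$, then for all $k\geq0$,
$$
\sup_J|\varphi^{(k)}|\leq C_k\,|J|^{-k}\bigl(|J|/|J'|\bigr)^\ell\sup_{J'}|\varphi| .
$$
\item[(iii)] Consider on $[0,1]$ a polynomial differential equation with $M$-tame coefficients. If its dimension, its degree, its coefficients and a solution are bounded by $M$, then that solution is $M'$-tame.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), take products of the differential systems, and adjoin to $z$ the primitives of its monomials.

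Now let $\varphi$ be scalar, with the coefficients of $P$ normalized to be at most $1$. Regard the coefficients of $P$ and $Q$ as indeterminates. By Hilbert's basis theorem, the ideal generated by the successive derivatives of $P$ along $Q$ is generated by those of order at most some $\ell$. Hence
\begin{equation}\label{noether}
\varphi^{(\ell+1)}=\sum_{i\leq\ell}R_i(z)\varphi^{(i)},
\end{equation}
where the polynomials $R_i$ have bounded degree and coefficients. By Gronwall's lemma, the norm $m$ of the $\ell$-jet of $\varphi$ at any one point controls all derivatives of $\varphi$ on $[0,1]$. If $J'$ is short, the Taylor polynomial at a point of $J'$ has supremum at least $|J'|^\ell m/C$ on $J'$, while the remainder is at most $C|J'|^{\ell+1}m$. This proves (ii).

For (iii), take as new unknowns the solution, the functions $z$, and the $\ell$-jets of the coefficients. They are bounded by (ii), and they solve an autonomous polynomial system by (\ref{noether}).
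\end{proof}

If $u$ is a tame control in $\G$ with trajectory $\gamma$, then $a_\gamma$ is tame by (i). Applying (ii) to $\lambda\circ a_\gamma$ for all $\lambda\in\g^*$, we obtain by duality
\begin{equation}\label{remez}
\B(a_\gamma,J,\theta)\subset\B\bigl(a_\gamma,J',C(|J|/|J'|)^\ell\theta\bigr).
\end{equation}

\begin{definition}
A control $u$ in $\G$, with trajectory $\gamma$, is $M$-regular on $J$ if it is $M$-tame and, for every $\theta>0$, there is $\lambda^\theta\in\g^*$ such that
$$
|\lambda^\theta\circ a_\gamma-u|\leq\frac{M\theta}{|J|}\ \mbox{ on }J,\qquad |\lambda^\theta|\leq\frac{M\theta^2}{|J|}\ \mbox{ on }\B_2(a_\gamma,J,\theta).
$$
\end{definition}

This property is preserved by restriction, and by left translations, dilations and affine reparametrizations of $\gamma$. Constant controls are $1$-regular. Letting $\theta\to0$ shows that a regular control is normal, since the functions $\lambda\circ a_\gamma$ form a finite-dimensional space. Finally, if $w$ and $g$ are as in (\ref{box}) for the system $(\G,a_\gamma)$ on $[t_0,t_1]\subset J$, then
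\begin{equation}\label{cal}
\Bigl|\int_{t_0}^{t_1}\langle u,w\rangle-\lambda^\theta\bigl(\log g(t_1)-\log g(t_0)\bigr)\Bigr|\leq\frac{CM\theta^2}{|J|}.
\end{equation}

\subsection{Blow-ups}

From now on, $I$ is either $[-1,1]$ or $[0,1]$, and $I_\infty$ is accordingly $\R$ or $[0,\infty)$. A \emph{reference sequence} is a sequence of controls $\bar u_j$ that are $M$-regular on $R_jI$, with $M$ fixed and $R_j\to\infty$. Let $\bar\gamma_j$ be the trajectory with $\bar\gamma_j(0)=0$, and set $a_j:=a_{\bar\gamma_j}$.

For each $j$, identify $\g$ linearly with $\R^n$ so that $\B(a_j,[0,1],1)$ lies between the balls of radii $1$ and $\sqrt n$. The structure constants are then bounded. Along a subsequence they converge to those of a nilpotent group $\G_\infty$, with Lie algebra $\g_\infty$. By Lemma \ref{LEMtame}(ii), we may also assume that $a_j$ converges smoothly on compact sets to a polynomial map $a$. We call $(\G_\infty,a)$ a \emph{blow-up}. It is steady, because $a$ is polynomial and $\B(a,[0,1],1)$ contains the unit ball. Consequently, for fixed $J$ and $\theta$, the sets $\B(a_j,J,\theta)$ lie between two fixed balls for $j$ large.

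A \emph{limit minimizer} is a limit $v$ in $L^2_{loc}(I_\infty)$ of $u_j-\bar u_j$, where $u_j$ is a minimizer in $\G$ on any given $J\subset I_\infty$ for $j$ large. We denote by $\gamma_j$ and $c$ the trajectories of $u_j$ and $v$ that vanish at time $0$. Then $c_j:=\gamma_j\bar\gamma_j^{-1}\to c$ and $a_{\gamma_j}\to a_c$ locally uniformly. The zero control is always a limit minimizer. Indeed, by (\ref{cal}), a loop $w$ of $(\G,a_j)$ satisfies $|\int\langle\bar u_j,w\rangle|\leq C\|w\|_{L^1}^2/R_j$, so $\bar u_j$ minimizes on $J$ for $j$ large.

Let $\lambda_j$ be the covector $\lambda^1$ of $\bar u_j$, and set
$$
S_j(t,g):=\frac12\int_0^t|\bar u_j|^2+\lambda_j(\log g).
$$
The \emph{action} of a control $w$ steering $(t_0,g_0)$ to $(t_1,g_1)$ in $(\G,a_j)$ is $A_j(w):=\frac12\|\bar u_j+w\|^2-S_j(t_1,g_1)+S_j(t_0,g_0)$. Its minimum is
$$
\D_j(t_0,g_0;t_1,g_1):=\frac{d\bigl(g_0\bar\gamma_j(t_0),g_1\bar\gamma_j(t_1)\bigr)^2}{2(t_1-t_0)}-S_j(t_1,g_1)+S_j(t_0,g_0).
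$$
Let $\D(t_0,g_0;t_1,g_1)$ be the infimum of $\frac12\|w\|^2$ for the same problem in the blow-up. When $(t_0,g_0)$ and $(t_1,g_1)$ stay in a compact set,
\begin{equation}\label{action}
\Bigl|A_j(w)-\frac12\|w\|^2\Bigr|\leq\frac{C}{R_j}\bigl(1+\|w\|^2\bigr).
\end{equation}
To see this, apply (\ref{cal}) with $\theta=1+\|w\|_{L^1}$, and note that $|\lambda^\theta-\lambda_j|\leq C\theta/R_j$ on $\B(a_j,[0,1],1)$ by the definition of regularity.

Let $Y_{j,i}(t)$ and $Y_i(t)$ be the left-invariant vector fields $a_j(t)X_i$ and $a(t)X_i$. Set $\beta_{j,i}:=Y_{j,i}S_j-\langle\bar u_j,X_i\rangle$. By (\ref{bch}) and regularity, this is a polynomial in $\log g$ whose coefficients tend to $0$ locally uniformly in $t$. For a function $U(t,x)$, a direct computation gives
\begin{equation}\label{conj}
L_j\Bigl(e^{S_j}\,U\bigl(t,g\bar\gamma_j(t)\bigr)\Bigr)=e^{S_j}\Bigl(\partial_tU-\frac12\Delta U\Bigr)\bigl(t,g\bar\gamma_j(t)\bigr),
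\end{equation}
where $L_j:=\partial_t-\frac12\sum_i(Y_{j,i}-\beta_{j,i})^2$. These operators and their adjoints converge to $L:=\partial_t-\frac12\sum_iY_i^2$ and its adjoint. The fields $\partial_t$ and $Y_i$ generate all directions, so $L$ is hypoelliptic by H\"ormander's theorem \cite{hormander}.

\section{Proof of the results}\label{SECproof}

\subsection{Proof of Theorem \ref{THM1}}

We introduce two properties of $\G$:
\begin{itemize}
\item[(A)] every blow-up with $I_\infty=\R$ has a nonsingular loop on some interval;
\item[(B$_I$)] in every blow-up defined on $I_\infty$, every limit minimizer is normal on some interval.
\end{itemize}
We first show that together they make minimizers uniformly regular. We then derive them from $\Delta f\leq N$, and separately from (iii).

\begin{lemma}\label{LEMball}
Assume (A). For every $M$ there is $C$ such that, if $\bar u$ is $M$-regular on $J$ with trajectory $\gamma$, then:
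\begin{itemize}
\item[(i)] for every $\xi\in\B(a_\gamma,J,\theta)$, some $w$ with $\|w\|_J^2\leq C\theta^2/|J|$ steers $0$ to $\exp\xi$ in $(\G,a_\gamma)$;
\item[(ii)] if $u$ is a minimizer on $J\supset J'$, then $\|u-\bar u\|_J\leq C(|J|/|J'|)^C\|u-\bar u\|_{J'}$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) By scaling, it suffices to find $\epsilon>0$ such that, for $J=[0,1]$, every element of $\exp(\epsilon\B(a_\gamma,J,1))$ is reached with $\|w\|\leq1$. Suppose that this fails for controls $\bar u_j$ and vectors $\xi_j$, with $\epsilon_j\to0$. If $r_j\to0$ slowly enough, (\ref{remez}) gives $\xi_j\in o(1)\B(a_{\gamma_j},J_j,r_j)$, where $J_j=[\frac12,\frac12+r_j]$. Reparametrize so that $J_j$ becomes $[0,1]$, translate, and dilate by $1/r_j$. We obtain a reference sequence with $I_\infty=\R$, in whose coordinates $\xi_j\to0$. By the implicit function theorem at a nonsingular loop, $\exp\xi_j$ is reached by controls of bounded norm. In the original variables these controls have squared norm $O(r_j)$, a contradiction.

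(ii) Set $w=u-\bar u$ and $\theta=\|w\|_{L^1(J)}$. By (\ref{box}) and (i), some $w'$ with $\|w'\|_J^2\leq C\theta^2/|J|$ has the same end point as $w$ in $(\G,a_\gamma)$. Minimality and (\ref{cal}) give
$$
\|w\|_J^2\leq\|w'\|_J^2+2\int_J\langle\bar u,w'-w\rangle\leq\frac{C\theta^2}{|J|}.
$$
On the other hand, $\theta\leq|J|^{1/2}\|w\|_{J'}+|J\setminus J'|^{1/2}\|w\|_J$. Hence $\|w\|_J\leq C\|w\|_{J'}$ as soon as $|J\setminus J'|/|J|$ is below a fixed constant. Iterating this inequality proves (ii).
\end{proof}

\begin{lemma}\label{LEMconv}
Assume (A). In every blow-up, $\D$ is finite and continuous on $\{t_0<t_1\}$, and $\D_j\to\D$ locally uniformly there. If the $u_j$ are minimizers on $J$ and $u_j-\bar u_j$ is bounded in $L^2$ on a subinterval, then a subsequence of $u_j-\bar u_j$ converges strongly in $L^2(J)$ to a minimizer of $(\G_\infty,a)$.
\end{lemma}

\begin{proof}
The $\D_j$ are locally bounded by Lemma \ref{LEMball}(i) and (\ref{action}). Consider convergent sequences of end points. By (\ref{action}) and weak compactness, $\liminf\D_j\geq\D$.

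For the opposite inequality, let $v$ be admissible for the limit problem, and let $J'$ be a short interior interval. Use $v$ forwards from the initial point up to $J'$, and backwards from the final point down to $J'$. The displacement $\exp\xi_j$ still required on $J'$ converges to the one produced by $v|_{J'}$ in the blow-up. Thus $\xi_j\in\B(a_j,J',C\theta)$ for $j$ large, where $\theta=\|v\|_{L^1(J')}+|J'|$ and $C$ is independent of $J'$. By Lemma \ref{LEMball}(i), this displacement is achieved with squared norm at most $C(\|v\|_{J'}^2+|J'|)$, which is arbitrarily small. So $\limsup\D_j\leq\D$. This proves the first assertion.

By Lemma \ref{LEMball}(ii), $v_j=u_j-\bar u_j$ is bounded in $L^2(J)$. Let $v$ be a weak limit. Since $v_j$ minimizes $A_j$, we have $\frac12\|v_j\|^2\to\D\leq\frac12\|v\|^2$. Hence the convergence is strong and $v$ is a minimizer.
\end{proof}

For later use, note that both lemmas hold for constant reference controls as soon as (A) holds for the blow-ups of constant controls.

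\begin{lemma}\label{LEMlift}
Let $v=p\circ a_c$ be a normal control of a blow-up on $J$, and let $t_0\in J$. Let $\bar u_j^p$ be the normal control of $\G$ with covector $\lambda_j+p$ whose trajectory equals $c(t_0)\bar\gamma_j(t_0)$ at time $t_0$. Then, for $j$ large, $\bar u_j^p$ is $M'$-regular on $J$ with $M'$ independent of $j$, and $\bar u_j^p-\bar u_j\to v$ uniformly. This holds locally uniformly in $p$, together with the convergence of the first derivatives in $p$.

If (A) holds, a limit minimizer that is normal on some interval is normal on $I_\infty$.
\end{lemma}

\begin{proof}
Write the trajectory as $g\bar\gamma_j$. Then $\dot g=g\cdot a_jw$, where
$$
w=\bar u_j^p-\bar u_j=p\circ\Ad_ga_j+\lambda_j\circ(\Ad_ga_j-a_j)+(\lambda_j\circ a_j-\bar u_j).
$$
The last two terms are polynomials in $\log g$ whose coefficients tend to $0$. So $\log g$ solves a polynomial equation with bounded tame coefficients, which converges to the equation of $\log c$. This gives the convergence, and Lemma \ref{LEMtame} gives the tameness. For $\theta\geq1$, the covector $\lambda^\theta$ of $\bar u_j$ also serves for $\bar u_j^p$, by (\ref{box}). For $\theta\leq1$ we use $\lambda_j+p$. It represents $\bar u_j^p$ exactly, and it is bounded on $\B_2(\Ad_ga_j,J,1)$, hence by $C\theta^2$ on $\B_2(\Ad_ga_j,J,\theta)$.

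Now let the limit minimizer $v=\lim(u_j-\bar u_j)$ be normal on $J'$. Let $J\supset J'$ be any interval in $I_\infty$ to which this normal control can be continued, and let $\bar u_j^p$ be its lift. Since $\|u_j-\bar u_j^p\|_{J'}\to0$, Lemma \ref{LEMball}(ii) gives $\|u_j-\bar u_j^p\|_J\to0$. So $v$ coincides with the continuation on $J$. As $c$ is locally bounded, the continuation exists on all of $I_\infty$.
\end{proof}

\begin{proposition}\label{PROPreg}
Assume (A) and (B$_I$). Then there are $M$ and $\rho\in(0,1)$ such that every minimizer on $I$ is $M$-regular on $\rho I$.
\end{proposition}

\begin{proof}
Suppose not. Call \emph{configuration} a reference sequence $\bar u_j$ with a blow-up, together with minimizers $u_j$ on $R_jI$ and numbers $\epsilon_j\to0$, such that:
\begin{itemize}
\item $u_j$ is not $M_j$-regular on $\epsilon_jI$, where $M_j\to\infty$;
\item $u_j-\bar u_j$ converges to a limit minimizer $v$ with $\|v\|_I=1$.
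\end{itemize}
Configurations exist. Indeed, take minimizers on $I$ that are not $j$-regular on $j^{-1}I$, stretch time by $j^{1/2}$, dilate, set $\bar u_j=0$, and apply Lemma \ref{LEMconv}.

Attach to a configuration the space of functions $F:=\{q\circ a_c\mid q\in\g_\infty^*\}$, whose dimension is at most $n$. Choose a configuration for which $\dim F$ is maximal. By (B$_I$) and Lemma \ref{LEMlift}, $v=p\circ a_c$ on $I_\infty$ for some $p$. In particular $v\in F$, and $F$ consists of analytic functions. We construct a configuration with a larger space.

\smallskip
\emph{A better reference sequence.} Let $\Sigma\subset\g_\infty^*$ be a subspace that $q\mapsto q\circ a_c$ maps isomorphically onto $F$. For small $q\in\Sigma$, let $v^q$ be the normal control on $I$ with covector $p+q$ whose trajectory vanishes at time $0$. Its derivative $\psi$ at $q=0$, in a direction $q$, solves
$$
\psi(t)=q\circ a_c(t)+p\Bigl(\Bigl[\int_0^ta_c\psi,\ a_c(t)\,\cdot\,\Bigr]\Bigr).
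$$
The integral operator on the right has norm $O(r)$ on $L^2(rI)$. Let $\Pi_r$ be the orthogonal projection of $L^2(rI)$ onto $F$. For $r$ small, $q\mapsto\Pi_r(v^q-v)$ is thus a local diffeomorphism from $\Sigma$ to $F$. By Lemma \ref{LEMlift}, it is the $C^1$ limit of $q\mapsto\Pi_r(\bar u_j^{p+q}-u_j)$. Hence the latter map has a zero $q_{j,r}$, which tends to $0$ as $j\to\infty$.

Let $\bar u_j'$ be the control $\bar u_j^{p+q}$ for $q=q_{j,r_j}$, and let $a_j'$ be the associated map. If $r_j\to0$ slowly enough, then $\epsilon_j/r_j\to0$ and
\begin{equation}\label{flat}
\|u_j-\bar u_j'\|_I+\sup_I|a_j'-a_c|=o(r_j^k)\qquad\forall k .
\end{equation}
The $\bar u_j'$ are uniformly regular on $I$. So $\theta_j:=r_j^{1/2}\|u_j-\bar u_j'\|_{r_jI}$ is positive for $j$ large. Replace $u_j$ and $\bar u_j'$ by $(r_j/\theta_j)u_j(r_jt)$ and $(r_j/\theta_j)\bar u_j'(r_jt)$. By Lemma \ref{LEMconv} we obtain a new configuration, with limit minimizer $v'$ and space $F'\ni v'$. Up to a dilation of $\g$, its maps are $\theta_ja_j'(r_jt)$.

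\smallskip
\emph{The dimension increases.} Choose a basis $\varphi_i=q_i\circ a_c$ of $F$ whose leading Taylor terms $\varphi_i^0(t)=t^{k_i}e_i$ at $0$, with $e_i\in V_1$, are linearly independent. Since $u_j-\bar u_j'$ is orthogonal to $\varphi_i$ on $r_jI$, the limit $v'$ is orthogonal to $\varphi_i^0$ on $I$. Consider the covectors $\nu_j=\theta_j^{-1}r_j^{-k_i}q_i$. By (\ref{flat}),
$$
\nu_j\circ\theta_ja_j'(r_jt)\to\varphi_i^0(t),\qquad \nu_j=O(\theta_jr_j^{-k_i})=o(1)\ \mbox{ on }\B_2(a_j',[0,r_j],\theta_j).
$$
So $\nu_j$ is bounded in the coordinates of the new blow-up, and any limit vanishes on all brackets. Such a covector is invariant under the adjoint action, hence $\varphi_i^0\in F'$. Thus $F'$ contains the $\varphi_i^0$ and the non-zero function $v'$ orthogonal to them. This contradicts the maximality of $\dim F$.
\end{proof}

\begin{proposition}\label{PROPconseq}
If (A) and (B$_{[0,1]}$) hold, then all minimizers are normal, and assertions (ii) and (iii) of Theorem \ref{THM1} hold.
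\end{proposition}

\begin{proof}
Let $u$ be a minimizer on $[0,1]$, with trajectory $\gamma$ from $0$ to $x$. Apply Proposition \ref{PROPreg} to its restrictions and their time reversals. It follows that $u$ is $M$-regular on every interval of length $\rho/2$. So $u$ is locally normal, hence analytic, hence normal on $[0,1]$.

Let $J=[1-\rho/2,1]$. Using Lemma \ref{LEMtame}(ii) along a chain of overlapping intervals, as in (\ref{remez}), we get $\B_u(\theta)\subset\B(a_\gamma,J,C\theta)$. Lemma \ref{LEMball}(i) then gives (iii).

For (ii), set $\theta=|Y|$ and $\xi=a_\gamma(1)Y$, so that $x\exp(\pm Y)=\exp(\pm\xi)x$. These two points are reached by controls $u+w_\pm$, with $w_\pm$ supported in $J$ and $\|w_\pm\|\leq C\theta$. By (\ref{cal}),
$$
f(x\exp(\pm Y))\leq\frac12\|u+w_\pm\|^2\leq f(x)\pm\lambda^\theta(\xi)+C\theta^2 .
$$
Adding the two inequalities gives (ii).
\end{proof}

We now use the bound on the sub-Laplacian.

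\begin{lemma}\label{LEMA}
If $\Delta f\leq N$, then (A) holds.
\end{lemma}

\begin{proof}
In a blow-up with $I_\infty=\R$, let $O$ be the set of points $g$ such that a nonsingular control steers $(-1,g)$ to $(0,0)$. It is open, and it is non-empty by Lemma \ref{LEMsteady}. Take a non-zero $\chi\in C_c^\infty(O)$ with $0\leq\chi\leq1$. Let $\Phi$ be the solution of $L\Phi=0$ on $[-1,0]\times\G_\infty$ with $\Phi(-1,\cdot)=\chi$ given by
$$
\Phi(t,g)=\mathbb E\,\chi(gZ^t).
$$
Here $Z^t$ is the end point of the system driven by a Brownian motion, in the Stratonovich sense, from $0$ at time $t$ backwards to time $-1$. The function $\Phi$ is smooth and tends to $0$ as $g\to\infty$, uniformly in $t$. By the support theorem \cite{sv}, the law of $Z^0$ charges every open set that meets the end points of controlled trajectories. Hence $\epsilon:=\Phi(0,0)/4>0$.

Choose $T>1$ with $(1-1/T)^{-N/2}<1+\epsilon$. By (\ref{subsuper}) and (\ref{conj}),
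$$
\psi_j(t,g):=(1+t/T)^{-N/2}\exp\bigl(-\D_j(-T,0;t,g)\bigr)
$$
is a subsolution of $L_j$. The zero control shows that $\psi_j(0,0)\geq1$. By (\ref{action}), $\psi_j\leq1+\epsilon$ on any compact subset of $[-1,0]\times\G_\infty$ for $j$ large.

Suppose that $\psi_j(-1,\cdot)\to0$ uniformly on the support of $\chi$. Take a large ball $\Omega$ such that $\Phi<\epsilon$ on $[-1,0]\times\partial\Omega$, and set $\Psi:=1+2\epsilon+\epsilon(t+1)-\Phi$. Since $L\Psi=\epsilon$, for $j$ large $\Psi$ is a supersolution of $L_j$ on $[-1,0]\times\Omega$. It dominates $\psi_j$ on the parabolic boundary. Therefore $1\leq\psi_j(0,0)\leq\Psi(0,0)=1-\epsilon$, which is absurd.

Hence $\D_j(-T,0;-1,g_j)$ is bounded above along a subsequence, for some $g_j\to g\in O$. By (\ref{action}) and weak compactness, a control steers $(-T,0)$ to $(-1,g)$ in the blow-up. Following it by a nonsingular control from $(-1,g)$ to $(0,0)$ gives a nonsingular loop.
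\end{proof}

\begin{lemma}\label{LEMB}
If $\Delta f\leq N$, then (B$_{[-1,1]}$) and (B$_{[0,1]}$) hold.
\end{lemma}

\begin{proof}
Let first $v$ be a limit minimizer on $\R$. By Lemmas \ref{LEMA} and \ref{LEMconv}, it minimizes on every interval. Set $e(t)=\frac12\int_0^t|v|^2$. For $T\geq2$ and $|t|\leq1$, define
$$
b_T^+(t,g)=e(-T)+\D(-T,c(-T);t,g),\qquad b_T^-(t,g)=e(T)-\D(t,g;T,c(T)).
$$
These functions are continuous and vanish at $(0,0)$. The triangle inequality gives $b_2^-\leq b_T^-\leq b_T^+\leq b_2^+$.

With $x^\pm=\gamma_j(\pm T)$, consider on $[-1,1]\times\G$ the functions
\begin{align*}
U^+(t,x)&=(1+t/T)^{-N/2}\exp\Bigl(-\frac{d(x^-,x)^2}{2(T+t)}\Bigr),\\
U^-(t,x)&=(1-t/T)^{-N/2}\exp\Bigl(\frac{d(x,x^+)^2}{2(T-t)}-\frac{d(x^-,x^+)^2}{4T}\Bigr).
\end{align*}
By (\ref{subsuper}), $U^+$ is a subsolution and $U^-$ is a supersolution of $\partial_t-\frac12\Delta$. By the triangle inequality, $U^+\leq\kappa_TU^-$ at $t=-1$, where $\kappa_T=(\frac{T+1}{T-1})^{N/2}$. Let $U$ be the bounded solution of the heat equation that equals $U^+$ at $t=-1$. Both $U$ and $U^+$ vanish at infinity, so the maximum principle gives $U^+\leq U\leq\kappa_TU^-$.

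Transform $U$ as in (\ref{conj}), multiply by the constant $\exp(-S_j(-T,c_j(-T))-e(-T))$, and let $j\to\infty$. Since $\D_j\to\D$ locally uniformly, we obtain as a weak limit a solution $h_T$ of $Lh_T=0$ on $(-1,1)\times\G_\infty$ with
$$
(1+t/T)^{-N/2}e^{-b_T^+}\leq h_T\leq\kappa_T(1-t/T)^{-N/2}e^{-b_T^-}.
$$
A second weak limit, as $T\to\infty$, gives a solution $h$ with $e^{-b_2^+}\leq h\leq e^{-b_2^-}$. It is smooth by hypoellipticity. Thus $\varphi=-\log h(0,\cdot)$ is a smooth function below $b_2^+(0,\cdot)$ that touches it at $0$. Consequently $v|_{[-2,0]}$ minimizes $\frac12\|w\|^2-\varphi(g(0))$ among all controls $w$, where $g$ is the trajectory starting from $c(-2)$. Differentiating shows that $v$ is normal on $[-2,0]$. This proves (B$_{[-1,1]}$).

Let now $v$ be a limit minimizer on $[0,\infty)$. By Proposition \ref{PROPreg} for $I=[-1,1]$, the $u_j$ are $M$-regular on $J=[1-\rho,1+\rho]$. Fix $\theta\leq1$, let $\lambda_j^\theta$ be the corresponding covector of $u_j$, and set $p_j=\lambda_j^\theta-\lambda_j$. Then $p_j$ is bounded on $\B_2(a_{\gamma_j},J,1)$, and
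$$
p_j\circ a_{\gamma_j}=u_j-\bar u_j+O(\theta)+o(1)\quad\mbox{on }J.
$$
The left-hand side is uniformly tame and bounded in $L^2(J)$, hence uniformly bounded by Lemma \ref{LEMtame}(ii). So $p_j$ is bounded on $\B(a_{\gamma_j},J,1)$. These sets contain a fixed ball, because $a_c$ agrees with $a$ modulo brackets and therefore generates $\g_\infty$. A limit $p$ satisfies $\|p\circ a_c-v\|_J\leq C\theta$. As $\theta$ is arbitrary, $v$ is normal on $J$.
\end{proof}

There is a second way to obtain (A) and (B$_I$). Let $v$ be a limit minimizer. Choose $J$ such that the span $W$ of the images of $a_c(t)$, $t\in J$, has minimal dimension. Then $(\G_\infty,a_c)$ is steady on $J$. Let $W^k$ be spanned by the brackets of length at most $k$ of elements of $W$. The graded algebra $\n=\bigoplus\n_k$, with $\n_k=W^k/W^{k-1}$, is stratified and has first layer $W$. We call the steady system $(\exp\n,a_c|_J)$ a \emph{tangent system} along $v$. It is \emph{controllable} if every point can be reached from $0$ on every subinterval.

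Identify $\n$ with $\g_\infty$ by choosing complements, and let $\delta_\epsilon$ be the dilations of $\n$. The brackets $\delta_\epsilon^{-1}[\delta_\epsilon\,\cdot,\delta_\epsilon\,\cdot]$ of $\g_\infty$ converge to the bracket of $\n$ as $\epsilon\to0$. So if $\mathcal E$ is the End-Point mapping of $(\G_\infty,a_c)$, then $w\mapsto\delta_\epsilon^{-1}\mathcal E(\epsilon w)$ converges in $C^1$ on bounded sets to that of the tangent system.

\begin{proposition}\label{PROPtangent}
If the tangent systems along all limit minimizers are controllable, then (A) and (B$_I$) hold.
\end{proposition}

\begin{proof}
By Lemma \ref{LEMsteady} and controllability, a tangent system has a nonsingular loop $w$ supported in the first half of $J$. By the implicit function theorem, every nonsingular loop $w'$ of the tangent system is a limit of controls $w_\epsilon'$ such that $\epsilon w_\epsilon'$ is a nonsingular loop of $(\G_\infty,a_c)$. For $v=0$ this proves (A).

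By Lemma \ref{LEMconv}, any limit minimizer $v$ is then a minimizer. Comparing it with $v+\epsilon w_\epsilon'$ gives $\int\langle v,w'\rangle\geq0$. Since $\delta_{-1}$ is an automorphism of $\n$, the control $-w'$ is also a nonsingular loop, so $\int\langle v,w'\rangle=0$. This holds for all loops $w'$ near $w$. The Lagrange rule gives $v=p\circ\Ad_ga_c$ in $\n$, where $g$ is the trajectory of $w$. On the second half of $J$ we have $g=0$, so $v=p\circ a_c$ is normal there.
\end{proof}

We can now conclude. By Lemma \ref{LEMlap}, (i) implies $\Delta f\leq N$. So does (ii) for some $N$, because second differences converge to $X_i^2f$ in the sense of distributions. If $\Delta f\leq N$, then Lemmas \ref{LEMA} and \ref{LEMB} and Proposition \ref{PROPconseq} give (ii), (iii) and the normality of minimizers. Lemma \ref{LEMlap} then gives negligible cut loci and $\MCP(0,N)$ with the same $N$.

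Finally, assume (iii). Consider a tangent system along $v=\lim(u_j-\bar u_j)$ and an interval $J'\subset J$. Apply (iii) to $u_j|_{J'}$ with $\theta=\epsilon$ and take weak limits as $j\to\infty$. Every point of $\exp\B(a_c,J',\epsilon)$ is then reached in $(\G_\infty,a_c)$ by a control of norm $O(\epsilon)$. Apply $\delta_\epsilon^{-1}$ and take weak limits as $\epsilon\to0$. The tangent system reaches on $J'$ a neighborhood of $0$, hence every point by dilation. Propositions \ref{PROPtangent} and \ref{PROPconseq} give (ii). \qed

\subsection{Proof of Theorem \ref{THM2}}

By Propositions \ref{PROPtangent} and \ref{PROPconseq} and Theorem \ref{THM1}, it suffices to show that tangent systems are controllable. The maps $a_j(t)$ are complex linear, so multiplication by $i$ sends $\B(a_j,[0,1],1)$ into a fixed multiple of itself. The complex structures are therefore bounded in the coordinates of a blow-up, and we may assume that they converge. Then $\g_\infty$ and $\n$ are complex Lie algebras, and $a_c(t)$ is complex linear.

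Split a given subinterval into two halves. On each half, Lemma \ref{LEMsteady} provides a finite-dimensional complex space of controls on which the End-Point mapping is somewhere a submersion. By (\ref{bch}) this mapping is a complex polynomial, so its image contains a non-empty Zariski open set. Call these two sets $O_1$ and $O_2$. For every $g$, the Zariski open sets $O_1$ and $gO_2^{-1}$ intersect. Hence $g\in O_1O_2$ is reached. \qed

\subsection{Proof of Theorem \ref{THM3}}

Given a map $a$ and a covector $\nu$, define the kernel and the quadratic form
$$
K(\tau,t)(Y,Y')=\nu\bigl([a(\tau)Y,a(t)Y']\bigr),\qquad Q(w)=\iint_{\tau<t}K(\tau,t)\bigl(w(\tau),w(t)\bigr).
$$

\begin{lemma}\label{LEMsign}
Assume that $\G$ satisfies $\MCP(0,N)$. Let $\gamma:[0,1]\to\G$ be a minimizing geodesic, $a=a_\gamma$, and $\nu\in\g^*$ with $\nu\circ a=0$. If $Q\geq0$ on $\{\int aw=0\}$, then $K=0$.
\end{lemma}

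\begin{proof}
Let $\xi=[a(\tau)Y,a(t)Y']$ with $|Y|,|Y'|\leq1$. By Theorem \ref{THM1}(iii), $\exp(\theta^2\xi)$ is reached by $\theta w_\theta$ with $w_\theta$ bounded. By (\ref{bch}), a weak limit $w$ as $\theta\to0$ satisfies $\int aw=0$ and $\frac12Q(w)=\nu(\xi)$. So $\nu(\xi)\geq0$, and replacing $Y$ by $-Y$ gives $\nu(\xi)=0$.
\end{proof}

By the Jacobi identity, $b=b_{\mu,X}$ is symmetric if and only if $\mu([X,V_2])=0$. Assume that $b$ is symmetric and $b\leq0$, which covers the semidefinite case up to the sign of $\mu$. Take $\gamma(t)=\exp(tX)$, and let $\nu$ be $\mu$ extended by zero on the other layers. Then $\nu\circ a_\gamma=0$ and $K(\tau,t)=(t-\tau)b$. If $\int a_\gamma w=0$, the primitive $y$ of $w$ vanishes at both ends, and $Q(w)=-\int b(y,y)\geq0$. Lemma \ref{LEMsign} gives $b=0$. This proves the first assertion.

For the converse we describe the obstructions to controllability.

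\begin{lemma}\label{LEMobs}
If a tangent system is not controllable, then there are an even integer $k$, a non-zero $\nu\in\n_k^*$ and an interval $J'$ such that:
\begin{itemize}
\item[(i)] $\nu\geq0$ at every end point on $J'$ whose components in $\n_1,\ldots,\n_{k-1}$ vanish;
\item[(ii)] $\nu$ vanishes on the brackets $[a_c(t)Y_1,[\ldots,a_c(t)Y_k]]$, $t\in J'$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $k$ be the least integer such that the quotient by the layers above $\n_k$ is not controllable, and work in that quotient. Let $\Gamma(J')$ be the set of $\xi\in\n_k$ such that $\exp\xi$ is reached on $J'$. It is a cone. It has non-empty interior, because a nonsingular control can be followed by one that cancels the lower layers. Moreover $\Gamma(J_1)+\Gamma(J_2)\subset\Gamma(J')$ for disjoint subintervals $J_1,J_2$ of $J'$.

We use the colourful Carath\'eodory theorem \cite{barany}: a vector of $\R^m$ that lies in the positive hull of each of $m$ sets is a non-negative combination of one element of each. If every $\Gamma(J')$ had positive hull $\n_k$, then using $\dim\n_k$ disjoint subintervals we would get $\Gamma(J')=\n_k$ for all $J'$, and the system would be controllable. So some $\Gamma(J')$ lies in a half-space $\{\nu\geq0\}$, which is (i). For odd $k$ the substitution $w\mapsto-w$ gives $\Gamma(J')=-\Gamma(J')$, which is impossible. Hence $k$ is even.

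For (ii), take a control that reaches $\exp(\pm[Y_1,[\ldots,Y_k]])$ in the free nilpotent group of step $k$, and concentrate it near an interior time $t$. The end point tends to $\exp(\pm\xi)$, where $\xi$ is the bracket in (ii). The quotient by $\n_k$ has nonsingular loops, which are arbitrarily small by dilation. So the errors in the lower layers can be cancelled by small controls on a later interval. Thus $\pm\xi$ lies in the closure of $\Gamma(J')$, and $\nu(\xi)=0$.
\end{proof}

When $k=2$, assertion (i) says that $Q\geq0$ on $\{\int_{J'}a_cw=0\}$, and (ii) says that $K(t,t)=0$. By steadiness, $K$ does not vanish identically on $J''\times J''$ for any subinterval $J''$. Extend $\nu$ to a covector of $\g_\infty=\R^n$, and let $p_j\in\g^*$ correspond to it under the $j$-th identification. Then $K$ is the uniform limit of
\begin{equation}\label{Kj}
K_j(\tau,t)(Y,Y')=p_j\bigl([\Ad_{\gamma_j(\tau)}Y,\Ad_{\gamma_j(t)}Y']\bigr).
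\end{equation}

Let $s\leq3$, and suppose that a tangent system is not controllable. Then $k=2$. If $x_j$ is the first-layer component of $\gamma_j$ and $\mu_j=p_j|_{V_3}$, then
$$
K_j(\tau,t)-K_j(\tau,t')=b_{\mu_j,\,x_j(t)-x_j(t')} .
$$
Since $K(t,t)=0$, it follows that $K(\tau,t)=\Lambda(t)-\Lambda(\tau)\in\overline{\mathcal C}$ for an absolutely continuous map $\Lambda$. This form is symmetric, because $K(\tau,t)^{T}=-K(t,\tau)$. If the primitive $y$ of $w$ vanishes at both ends, then $Q(w)=-\int\dot\Lambda(y,y)$. As $Q\geq0$ on a subspace of finite codimension, test functions concentrated at Lebesgue points give $\dot\Lambda\leq0$ almost everywhere. So $K(\tau,t)$ is symmetric and semidefinite, and the hypothesis forces $K=0$. This contradiction shows that all tangent systems are controllable, and we conclude as for Theorem \ref{THM2}. \qed

\subsection{Proof of Theorem \ref{THM4}}

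\paragraph{The group.} Let $\H$ be the Heisenberg group $\C^2\times\R$, with coordinates $(x,z)$ and $x=(x_1,x_2)$. Its Lie algebra is $\mathfrak h=\C^2\oplus\R Z$, with $[x,x']=\omega(x,x')Z$ and $\omega(x,x')={\rm Im}(\bar x_1x_1'+\bar x_2x_2')$. Let $q_1,\ldots,q_4$ be the real and imaginary parts of $x_1x_2$ and $(x_1+x_2)x_2$. These quadratic forms on $\R^4$ are nondegenerate and trace-free, and they vanish on $\Pi:=\{x_2=0\}$. With $R$ the rotation of $\R^2$ by $\pi/2$, define the $9\times9$ matrix
$$
P(x,z):={\rm diag}\bigl(z,\,q_1(x)R,\ldots,q_4(x)R\bigr),\qquad\mbox{so that}\quad P(h^{-1})=-P(h)^T.
$$
Let $\P$ be the space of polynomial maps $\H\to\R^9$ spanned by $h\cdot Y:=P(h^{-1}\,\cdot\,)Y$, for $h\in\H$ and $Y\in\R^9$. The group $\H$ acts on $\P$ by translation. The formula
$$
\sigma(h\cdot Y,h'\cdot Y'):=\langle Y',P(h^{-1}h')Y\rangle
$$
is skew-symmetric, and it evaluates its first argument at $h'$. It therefore defines an invariant skew form on $\P$. We have $\P=\P_1\oplus\P_2\oplus\P_3$, where $\P_i$ consists of the maps of weighted degree $3-i$, and $\P_1\simeq\R^9$. By homogeneity, $\sigma(\P_i,\P_l)=0$ unless $i+l=4$. Set
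$$
\g:=\mathfrak h\ltimes(\P\oplus\R T),\qquad[\varphi,\psi]=\sigma(\varphi,\psi)T\quad\forall\varphi,\psi\in\P,
$$
with $T$ central. This algebra is stratified by $V_1=\C^2\oplus\R^9$, $V_2=\R Z\oplus\P_2$, $V_3=\P_3$ and $V_4=\R T$. We compare the two scalar products
$$
|x_1|^2+|x_2|^2+|Y|^2\qquad\mbox{and}\qquad|x_1-x_2|^2+|x_2|^2+|Y|^2 .
$$

\paragraph{The first scalar product.} The control $u(t)=(e^{it},0)\in\C^2$, $t\in[0,1]$, is a minimizer in $\H$. It is also one in $\G$, since the projection onto $\H$ does not increase length. Let $\nu$ vanish on $\mathfrak h\oplus\P$, with $\nu(T)=1$. Then $\nu\circ a_\gamma=0$. The kernel $K$ involves only the first coordinate of $\R^9$, where it equals $\zeta(t-\tau)$ with $\zeta(r)=(r-\sin r)/2$.

Let $\int a_\gamma w=0$, and let $w_0$ be that coordinate of $w$. Evaluating the $\P$-component of the constraint at $\gamma(t)$ gives $\int_0^1\zeta(t-\tau)w_0(\tau)\,d\tau=0$ for all $t$. Hence $\eta(t)=\int_0^t\zeta(t-\tau)w_0(\tau)\,d\tau$ vanishes at $0$ and $1$ together with its first three derivatives. It satisfies $\eta^{(4)}+\ddot\eta=w_0/2$. By Wirtinger's inequality,
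$$
Q(w)=\int_0^1\eta w_0=2\int_0^1\bigl(\ddot\eta^2-\dot\eta^2\bigr)\geq0 .
$$
Since $K\neq0$, Lemma \ref{LEMsign} shows that no $\MCP(0,N)$ holds.

\paragraph{The second scalar product.} We show that all tangent systems are controllable. For a horizontal curve $\gamma$, let $h=(x,z)$ be its projection to $\H$, and let $y$ be its $\P_1$-component. Write $z(\tau,t)$ for the last coordinate of $h(\tau)^{-1}h(t)$, and $\osc$ for the oscillation of a function.

\begin{lemma}\label{LEMreduce}
If a tangent system is not controllable, then on some interval there are numbers $\Lambda_j$ such that
$$
\Lambda_j\osc(x_j)\bigl(\osc(x_{j,2})+\osc(y_j)\bigr)\to0,\qquad \limsup_j\,\sup_{\tau,t}|\Lambda_jz_j(\tau,t)|>0,
$$
where $x_j,y_j,z_j$ refer to the minimizing geodesics $\gamma_j$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{LEMobs}. In step four, brackets of length four do not depend on the times $t_i$. So (ii) excludes $k=4$, and $k=2$. Shrink $J'$ so that the span of the linear maps $a_c(t)$ is the same on all its subintervals. Set $\Lambda_j=p_j(T)$. For $Y,Y'\in\R^9$, formula (\ref{Kj}) reads
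\begin{equation}\label{KP}
K_j(\tau,t)(Y,Y')=\Lambda_j\bigl\langle Y',P\bigl(h_j(\tau)^{-1}h_j(t)\bigr)Y\bigr\rangle .
\end{equation}

Let $e_1,\ldots,e_{12}$ be the standard real basis of $V':=\C^2\oplus\R^8$, where $\R^8$ stands for the last eight coordinates. We claim that $\sum_iK(\tau,t)(e_i,e_i)=0$. The terms from $\R^8$ vanish by (\ref{KP}). For the others, write $g\in\G$ as $\exp(\varphi)h$ modulo the center, with $\varphi\in\P$. Then
$$
\sum_{i\leq4}[e_i,\Ad_ge_i]=-\sum_{i\leq4}e_i\cdot e_i\cdot\varphi=0,
$$
because $z$ and the $q_l$ are harmonic on $\H$. Taking $g=\gamma_j(\tau)^{-1}\gamma_j(t)$ proves the claim.

Let $\alpha$ be a scalar function, compactly supported in the interior of $J'$, with $\int\alpha a_c=0$. The numbers $Q(\alpha e_i)$ are non-negative and have sum zero. So each $\alpha e_i$ lies in the null space of $Q$ on $\{\int a_cw=0\}$. With $\xi(t)=\int^t\alpha\,a_ce_i$, this means that $\nu([\xi(t),a_c(t)\,\cdot\,])=p\circ a_c(t)$ for some $p\in W^*$. Since $\xi$ vanishes on an interval, $p=0$ by steadiness. By the choice of $J'$, we may prescribe $\alpha$ freely on either side of a given $t$, and restore the constraint on the other side. It follows that $K(\tau,t)(V',\cdot)=0$ for all $\tau,t\in J'$. As $K\neq0$, formula (\ref{KP}) shows that $\Lambda_jz_j$ does not tend to $0$.

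We now use the blocks of $K$ that vanish. Let $X\in\C^2$ and $Y\in\R^9$. Write $\gamma_j=\exp(\varphi_j)h_j$ modulo the center, and set $\tilde X=\Ad_{h_j(\tau)}X$. Then
$$
[\Ad_{\gamma_j(\tau)}X,\Ad_{\gamma_j(t)}Y]=\tilde X\cdot h_j(t)\cdot Y+\sigma\bigl(\varphi_j(\tau),\tilde X\cdot h_j(t)\cdot Y\bigr)T .
$$
Take the difference in $t$ and then in $\tau$. With $\hat x=x_j(t)-x_j(t')$ and $\hat y=y_j(\tau)-y_j(\tau')$, the resulting double difference of $K_j(X,Y)$ is $\Lambda_j\sigma(\hat y,X\cdot\hat x\cdot Y)$. Here $X\cdot\hat x\cdot Y$ is the constant obtained by differentiating $PY$ twice. Since $\omega$ and the $q_l$ are nondegenerate, we get $\Lambda_j\osc(x_j)\osc(y_j)\to0$.

Likewise, the double differences of (\ref{KP}) on $\R^8$ give, uniformly over all increments $\hat x,\hat x'$ of $x_j$,
$$
\Lambda_j\hat x_2\hat x_2'\to0,\qquad\Lambda_j(\hat x_1\hat x_2'+\hat x_2\hat x_1')\to0 .
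$$
In the second expression, the product of the two terms is $(\Lambda_j\hat x_1\hat x_2)(\Lambda_j\hat x_1'\hat x_2')$, which tends to $0$ by the case $\hat x=\hat x'$. So each term tends to $0$. Hence $\Lambda_j\osc(x_j)\osc(x_{j,2})\to0$.
\end{proof}

The theorem now follows from the next estimate, which contradicts the conclusion of Lemma \ref{LEMreduce}.

\begin{lemma}
For the second scalar product, every minimizing geodesic satisfies $|z(\tau,t)|\leq C\osc(x)\bigl(\osc(x_2)+\osc(y)\bigr)$.
\end{lemma}

\begin{proof}
We may work on $[0,1]$. Let $u$ be the control, and let $X\in\Pi$ be the constant closest to $u$ in $L^2$. Then $|X|\leq C\osc(x)$. Writing $\dot x=X+(\dot x-X)$ in
$$
z(\tau,t)=\frac12\int_\tau^t\omega\bigl(x-x(\tau),\dot x\bigr)
$$
gives $|z(\tau,t)|\leq C\osc(x)\|u-X\|$. So it suffices to prove that $\|u-X\|\leq C(\osc(x_2)+\osc(y))$.

If this fails, then after dilation there are minimizers $u_j$ with $\|u_j-X_j\|=1$ and $\osc(x_{j,2})+\osc(y_j)\to0$. Along constant controls $z(\tau,t)$ vanishes identically. By Lemma \ref{LEMreduce} and the first part of the proof of Proposition \ref{PROPtangent}, (A) holds for their blow-ups. So Lemma \ref{LEMconv} applies to the references $\bar u_j=X_j$. Thus $u_j-X_j$ converges to a minimizer $v$ of the blow-up, which has values in $\Pi$, mean zero and norm one.

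For $Y\in\C^2$ we have $a_j(t)Y=Y+t\,\omega(X_j,Y)Z$, and $(1+|X_j|)Z$ is bounded in the coordinates of the blow-up. Let $(X,\epsilon)\neq0$ be a limit of $(X_j,1)/(1+|X_j|)$. The end point in the blow-up of a control $w$ with values in $\C^2$ then depends only on
$$
\int_0^1w\qquad\mbox{and}\qquad\int_0^1t\,\omega(X,w)+\frac\epsilon2\iint_{\tau<t}\omega\bigl(w(\tau),w(t)\bigr).
$$
By the Lagrange rule, there is $(\kappa_0,\kappa_1)\neq0$ such that
$$
\kappa_0\langle v(t),Y\rangle+\kappa_1\,\omega\Bigl(tX+\epsilon\int_0^tv,\,Y\Bigr)
$$
is independent of $t$ for every $Y\in\C^2$. The orthogonal complement of $\Pi$ in $\C^2$ is $\{x_1=x_2\}$, and $\omega$ pairs it nondegenerately with $\Pi$. Taking $Y$ in this complement gives $\kappa_1(tX+\epsilon\int_0^tv)=0$. Whether or not $\kappa_1$ vanishes, it follows that $v$ is constant. This contradicts the fact that $v$ has mean zero and norm one.
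\end{proof}

\section{Comments and open problems}\label{SECcomments}

\subsection{Non-Lipschitz examples}

Consider the complex filiform algebra with basis $X_1,\ldots,X_{s+1}$ and brackets $[X_1,X_k]=X_{k+1}$ for $2\leq k\leq s$. A control $X_2+w$ that reaches $\exp(\epsilon X_{s+1})\exp(X_2)$ has $\int w=0$, so its squared norm is $|X_2|^2+\|w\|^2$. Along the line $\exp(tX_2)$, the brackets of length $k$ lie in $V_k\oplus V_{k+1}$. Hence (\ref{box}) gives $|\epsilon|\leq C\|w\|^{s-1}$ for small $w$. So $f$ increases by at least a constant times $|\epsilon|^{2/(s-1)}$. For $s\geq4$ the group is not Lipschitz, and Theorem \ref{THM2} applies to it while the theorem of \cite{br} does not.

\subsection{Goh--Legendre geodesics}

Let $\lambda(t)\in\g^*$ be a left-trivialized abnormal extremal with control $u$. The Goh condition says that $\lambda$ vanishes on $V_1\oplus V_2$. Differentiating gives $\lambda(t)([u(t),V_2])=0$ for almost every $t$. With $\mu=\lambda(t)|_{V_3}$, the form $b_{\mu,u(t)}$ is thus symmetric. Up to sign, it is the generalized Legendre form \cite{as}. By Theorem \ref{THM3}, no measure contraction property holds if this form is semidefinite and non-zero at one such time. Neither strict definiteness nor minimality of the curve is needed.

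The same theorem applies to every group with an Engel quotient, since the Engel form pulls back. This removes the Sard hypothesis from \cite[Theorem 1.9]{borza}. It also applies to the two six-dimensional algebras with
$$
[X_1,X_2]=X_4,\quad[X_1,X_3]=X_5,\quad[X_3,X_5]=X_6,
$$
and either $[X_2,X_4]=X_6$ (take $X=X_1$) or $[X_1,X_4]=X_6$ (take $X=X_2$). These are the groups $N_{6,3,1a}$ and $N_{6,2,6}$, left undecided in \cite[Remark 1.14]{borza}.

\subsection{Open problems}

Our arguments proceed by compactness and give no upper bound on the curvature exponent. Sharp values and lower bounds can be found in \cite{juillet,rifford,rizzi,nz}. We do not know whether the measure contraction property can depend on the scalar product in step three when $\dim V_3\geq2$. Finally, we have treated the conjecture of Borza and Rizzi only on Carnot groups. On general manifolds some tameness assumption is needed for positive results, since Rizzi and Zhang \cite{rz} have constructed a smooth ideal structure of step two with no measure contraction property.

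\end{document}
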